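\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{mainthm}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\indeg}{in}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\nn}{\mathbf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}[1]{{\textstyle\bigwedge^{#1}}}

\begin{document}

\title[Elementary quantum cluster positivity]{An elementary proof of quantum cluster positivity and the Lefschetz property}
\author{Claude}
\date{Autonomous unpublished manuscript}

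\begin{abstract}
To a framed quiver and a dimension vector we attach the alternating part of a quotient of two explicit polynomial ideals, acted on by a first order differential operator. Division with remainder and a residue pairing determine how these spaces change under mutation. It follows that every coefficient of a quantum cluster monomial is the character of such a space, on which the operator satisfies hard Lefschetz. This gives a short proof of the positivity theorem of Davison, Maulik, Sch\"urmann and Szendr\H oi, and of Davison's extension of it to all quivers, without Hodge theory, potentials or scattering diagrams.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $Q$ be a quiver on $n$ vertices with neither loops nor 2-cycles, and let $\Lambda$ be a compatible skew-symmetric form. From these data Berenstein and Zelevinsky~\cite{BZ} construct a quantum cluster algebra $\mathcal A_{\Lambda,Q}$, in which each cluster monomial is a Laurent polynomial in each cluster. Mutation involves division, so the signs of the coefficients cannot be read off from the definition.

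The purpose of this paper is to give an elementary proof of the following statement (Theorem~\ref{thm:main} below).

\begin{mainthm}
The expansion of a quantum cluster monomial $Y\in\mathcal A_{\Lambda,Q}$ in any quantum cluster $(Z_1,\dots,Z_n)$ is a finite sum
\[Y=\sum_{\nn\in\Z^n}c_\nn(q)\,Z_1^{\nn_1}\cdots Z_n^{\nn_n}\]
in which each $c_\nn(q)$ is a sum of polynomials
\[P_{N,d}(q)=q^{N/2}\bigl(q^{-d/2}+q^{1-d/2}+\dots+q^{d/2}\bigr),\]
all having the same $N$ and the same parity of $d$.
\end{mainthm}

This is the \emph{Lefschetz property}, conjectured by Efimov~\cite{Efi}; it implies quantum positivity. For quivers with a graded nondegenerate potential, it is the main theorem of Davison, Maulik, Sch\"urmann and Szendr\H oi~\cite{DMSS} on cluster algebras. Their argument has two parts. Work of Kontsevich--Soibelman, Nagao and Efimov~\cite{KS,Nag,Efi} expresses $c_\nn(q)$ through vanishing cycle cohomology, and Saito's theory of mixed Hodge modules gives purity and hard Lefschetz for that cohomology. Davison~\cite{Dav} removed the hypothesis on $Q$, again using mixed Hodge modules. We neither use nor reprove these results on vanishing cycles.

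There are other routes to positivity. Kimura and Qin~\cite{KQ} treat acyclic seeds. Davison and Mandel~\cite{DM} combine the scattering diagrams of~\cite{GHKK} with Donaldson--Thomas theory, and obtain positivity for all quivers and the Lefschetz property for acyclic ones. The recent preprint~\cite{OAI} proves the positivity of wall functions algebraically, by means of shuffle products. We know of no earlier proof of the theorem above, even under the hypothesis of~\cite{DMSS}, that avoids Hodge theory.

Our proof replaces vanishing cycle cohomology by a space of polynomials. Add to $Q$ a vertex $\infty$, whose arrows encode a vector $g\in\Z^n$, and call the result $Q^g$. Given a dimension vector $\gamma$, take $\gamma_i$ copies of each vertex $i$ and one variable $z_v$ for each copy $v$, and put $z_\infty=0$. Each total order on the copies and $\infty$ gives a polynomial, the product of $z_u-z_v$ over the arrows $u\to v$ that point backwards. Take the ideal generated by all these polynomials, modulo the ideal generated by those whose order does not begin with $\infty$. Its alternating part $H_\gamma(Q^g)$ is graded, and carries the operator
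\[L=\sum_{v\ne\infty}\bigl(z_v^2\partial_{z_v}-(\indeg(v)-1)z_v\bigr),\]
where $\indeg(v)$ counts the arrows ending at $v$. We prove the following (Corollary~\ref{cor:HL} and Theorem~\ref{thm:formula}).

\begin{mainthm}
For every quantum cluster monomial $Y$ and every seed with quiver $Q$, there is a vector $g$ such that
\begin{enumerate}
\item[(i)] $L$ satisfies hard Lefschetz on each $H_\gamma(Q^g)$;
\item[(ii)] the coefficients of $Y$ in the normalized monomials of this seed are the graded characters of the spaces $H_\gamma(Q^g)$.
\end{enumerate}
\end{mainthm}

Both parts follow by induction from a single comparison between a framed quiver and its mutation, Theorem~\ref{thm:mut}. The only outside inputs are the definition of quantum seed mutation and the finite-dimensional representation theory of $\mathfrak{sl}_2$. The Laurent phenomenon is obtained along the way, as is the classical positivity theorem of Lee and Schiffler~\cite{LS}.

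The construction has several antecedents. After division by Vandermonde determinants, the alternating part of our larger ideal comes from the spherical subalgebra of the shuffle algebra of~\cite{KS}. Our quotient imitates the presentation of semistable cohomology by Franzen and Reineke~\cite{FR}. The closest work is that of Gaiotto, Grygoryev and Li~\cite{GGL}. They propose the spherical shuffle algebra as a substitute for the cohomological Hall algebra with potential, and argue that bimodules built from framed quivers are freely generated by spaces of framed BPS states, the physical counterpart of cluster coefficients. Part~(ii) should be seen as a form of their prediction. Finally, splitting off the variables at one vertex and comparing what remains is modelled on Lusztig's treatment of braid symmetries~\cite[Ch.~38]{Lus}.

\medskip\noindent{\bf Outline.}
Section~\ref{sec:prelim} contains three lemmas of linear algebra. In Section~\ref{sec:HL} we define the spaces $H_\gamma$, compare them across a mutation and deduce hard Lefschetz. Section~\ref{sec:app} applies this to cluster algebras.

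\medskip\noindent{\bf Conventions.}
We write $\N=\Z_{\ge0}$ and $[t]_+=\max(t,0)$, applied to vectors entrywise. The standard basis of $\Z^n$ is $1_1,\dots,1_n$. The polynomials of degree less than $a$ in $x$ over a ring $R$ are denoted by $R[x]_{<a}$. If $R$ is a domain with fraction field $K$, and $E$ is an $R$-submodule of a $K$-vector space $W$, then $\Ext rE$ means the $R$-span in $\Ext r W$ of the wedge products of $r$ elements of $E$. In particular $\Ext0E=R$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lefschetz modules}

An \emph{$L$-module} is a $\Q$-vector space $H=\bigoplus_{j\in\Z}H^j$ with an operator $L$ such that $LH^j\subset H^{j+2}$. We call $j$ the \emph{weight}. On tensor products and exterior powers, weights add and $L$ acts by the Leibniz rule. We say that $H$ is \emph{Lefschetz} if it is finite-dimensional and $L^j\colon H^{-j}\to H^j$ is bijective for all $j\geq0$. Its character is $\ch H=\sum_j\dim(H^j)\,q^{j/2}$.

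The basic example, for $\nu\in\N$, is
\[V_\nu=\Q[x]_{<\nu},\qquad L=x^2\partial_x-(\nu-1)x,\]
where $x^i$ has weight $2i-(\nu-1)$. We have $\ch V_{d+1}=P_{0,d}(q)$.

\begin{lemma}\label{lem:lef}
\begin{enumerate}
\item[a)] A Lefschetz module is a direct sum of modules $V_\nu$.
\item[b)] Tensor products and exterior powers of Lefschetz modules are Lefschetz.
\item[c)] If two terms of a short exact sequence of $L$-modules are Lefschetz, so is the third.
\end{enumerate}
\end{lemma}

\begin{proof}
Part a) is the usual primitive decomposition: each vector in a basis of $\ker(L^{j+1}|_{H^{-j}})$ generates a summand $V_{j+1}$. Now $V_\nu$ is the $\nu$-dimensional irreducible representation of $\mathfrak{sl}_2$, with $L$ as raising operator. So the Lefschetz modules are exactly those underlying finite-dimensional representations of $\mathfrak{sl}_2$, which gives b). Part c) is the five lemma applied to $L^j$.
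\end{proof}

\subsection{A residue pairing}\label{sec:res}

Let $S$ be a finite set with a distinguished element $\infty$. Put $R=\Q[z_v: v\in S\setminus\{\infty\}]$ and $z_\infty=0$, and let $K$ be the fraction field of $R$. Fix $\alpha_v,\beta_v\in\N$ with $\alpha_v\beta_v=0$ for each $v\in S$. The polynomials
\[A=\prod_{v\in S}(x-z_v)^{\alpha_v},\qquad B=\prod_{v\in S}(x-z_v)^{\beta_v}\]
have no common root. Let $a$ and $b$ be their degrees. For $T\subset S$ put
\[f_T=\prod_{v\in T}(x-z_v)^{\beta_v}\prod_{v\notin T}(x-z_v)^{\alpha_v}.\]
Given a total order $w$ on $S$, let $E_w\subset R[x]$ be the ideal generated by the $f_T$ for all initial segments $T$ of $w$. It contains $f_\emptyset=A$ and $f_S=B$. Define $E'_w$ in the same way with $\alpha$ and $\beta$ interchanged; equivalently, $E'_w$ is the ideal $E$ of the reversed order. Write $\bar E_w$ and $\bar E'_w$ for the images of these ideals in the $b$-dimensional $K$-vector space $W=K[x]/(B)$. Define a bilinear form on $W$ by
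\[\langle f,h\rangle=\sum_{v:\,\beta_v>0}\Res_{x=z_v}\frac{fh}{AB}\,dx,\]
and set
\[\omega=1\wedge x\wedge\dots\wedge x^{b-1}\in\Ext bW,\qquad
\delta_w=\prod_{v<_wu}(z_v-z_u)^{\alpha_u\beta_v}.\]

\begin{lemma}\label{lem:dual}
The $R$-modules $\bar E_w$ and $\bar E'_w$ are free of rank $b$, and the form restricts to a perfect pairing $\bar E_w\times\bar E'_w\to R$. Moreover $\Ext b\bar E_w=R\,\delta_w\omega$.
\end{lemma}

\begin{proof}
List the linear factors $\ell_p=x-t_p$ of $AB$, for $1\le p\le a+b$, with multiplicity and in the order $w$. Let $P$ be the set of indices of the factors of $B$. Write $A_{>p}$ for the product of the factors of $A$ with index greater than $p$, and similarly for other ranges and for $B$. For $0\le p\le a+b$ put $f_p=B_{\le p}A_{>p}$. Then
\[f_p=\ell_pf_{p-1}\quad(p\in P),\qquad f_{p-1}=\ell_pf_p\quad(p\notin P).\]
Every generator $f_T$ of $E_w$ is one of the $f_p$, and by these relations every $f_p$ is a multiple of a generator. So the $f_p$ generate $E_w$. The relations also show that $f_{p-1}R[x]$ equals $Rf_{p-1}+f_pR[x]$ if $p\in P$, and lies in $f_pR[x]$ otherwise. Since $f_{a+b}=B$, the elements
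\[e_p=f_{p-1}=B_{<p}A_{>p}\qquad(p\in P)\]
span $\bar E_w$ over $R$. Reversing the order, we see that the elements $e'_p=A_{<p}B_{>p}$, for $p\in P$, span $\bar E'_w$.

If $p>p'$, then $B$ divides $e_pe'_{p'}$, so $\langle e_p,e'_{p'}\rangle=0$. If $p\le p'$, then
\[\frac{e_pe'_{p'}}{AB}=\prod_{p<i<p',\ i\notin P}\ell_i\ \Big/\prod_{p\le i\le p',\ i\in P}\ell_i .\]
All finite poles of this function are roots of $B$, so $\langle e_p,e'_{p'}\rangle$ is the coefficient of $x^{-1}$ in its expansion at infinity. This lies in $R$, and equals $1$ when $p=p'$. Thus the Gram matrix is unitriangular over $R$, which proves the first assertion.

The polynomials $B_{<p}$, for $p\in P$, are monic of degrees $0,\dots,b-1$, so their wedge product is $\omega$. The difference $e_p-A_{>p}(t_p)B_{<p}$ is divisible by $B_{\le p}$, so in $W$ it is a combination of the $B_{<p'}$ with $p'\in P$, $p'>p$. Hence the wedge product of the $e_p$ is $\prod_{p\in P}A_{>p}(t_p)\,\omega=\delta_w\omega$.
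\end{proof}

In particular the form on $W$ is nondegenerate. Extend it to exterior powers by determinants. For $0\le j\le b$, define a $K$-linear isomorphism $*\colon\Ext jW\to\Ext{b-j}W$ by
\begin{equation}\label{eq:star}
\xi\wedge *\eta=\langle\xi,\eta\rangle\,\omega\qquad\text{for all }\xi,\eta\in\Ext jW.
\end{equation}
Consider the basis of $\bar E'_w$ dual to $(e_p)$. The map $*$ sends a wedge product of $j$ of its members to $\pm\delta_w^{-1}$ times the wedge product of the complementary $e_p$. Therefore
\begin{equation}\label{eq:starlattice}
*\bigl(\delta_w\Ext j\bar E'_w\bigr)=\Ext{b-j}\bar E_w .
\end{equation}
The point is that one map $*$ does this for all orders $w$ at once.

Next, let $D=x^2\partial_x+\sum_{v\neq\infty}z_v^2\partial_{z_v}$. If $y,y'$ are any two of $x$ and the $z_v$, including $z_\infty=0$, then
\begin{equation}\label{eq:D}
D(y-y')=(y+y')(y-y').
\end{equation}
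So $D$ preserves every ideal generated by products of such differences. With $z_\alpha=\sum\alpha_vz_v$ and $z_\beta=\sum\beta_vz_v$, we have $DA=(ax+z_\alpha)A$ and $DB=(bx+z_\beta)B$. The operators
\[\nabla=D-(a-1)x-z_\beta,\qquad\nabla'=D-(b-1)x-z_\alpha\]
act on $K[x]$ and on $W$. For $c\in K$ we have $\nabla(cf)=D(c)f+c\nabla f$, and likewise for $\nabla'$. Hence both extend to exterior powers over $K$ by the Leibniz rule, acting as $D$ on the zeroth power.

\begin{lemma}\label{lem:equiv}
For $\eta\in\Ext jW$ we have $\nabla(*\eta)=*(\nabla'\eta-az_\beta\,\eta)$.
\end{lemma}

\begin{proof}
For $\varphi=fh/(AB)$, the formulas for $DA$ and $DB$ give
\[\frac{(\nabla f)h+f\,\nabla'h}{AB}=D\varphi+2x\varphi=\partial_x(x^2\varphi)+\sum_{v\ne\infty}z_v^2\partial_{z_v}\varphi.\]
Taking the residue at $x=z_u$ kills $x$-derivatives and commutes with each $\partial_{z_v}$, as one sees by expanding in powers of $x-z_u$. Hence $D\langle f,h\rangle=\langle\nabla f,h\rangle+\langle f,\nabla'h\rangle$, and the same identity follows on exterior powers.

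We also have $\nabla x^i=(i+1-a)x^{i+1}-z_\beta x^i$, and in $W$ the element $x^b$ equals $z_\beta x^{b-1}$ plus lower powers of $x$. So
\[\nabla\omega=\bigl((b-a)z_\beta-bz_\beta\bigr)\omega=-az_\beta\,\omega .\]
(For $b=0$ both sides are zero.) Now apply $\nabla$ to \eqref{eq:star} and cancel $\nabla\xi\wedge*\eta=\langle\nabla\xi,\eta\rangle\omega$. What remains is $\xi\wedge\nabla(*\eta)=\langle\xi,\nabla'\eta-az_\beta\eta\rangle\,\omega$ for all $\xi$.
\end{proof}

\section{Mutation and hard Lefschetz results}\label{sec:HL}

A \emph{framed quiver} is a finite quiver $\Gamma$ without loops on the vertex set $\{1,\dots,n,\infty\}$. For the moment 2-cycles are allowed.

Let $\gamma\in\N^n$. Put $|\gamma|=\gamma_1+\dots+\gamma_n$ and $\gamma_\infty=1$. Form a quiver $\Gamma(\gamma)$ with $\gamma_i$ vertices of each \emph{colour} $i\in\{1,\dots,n,\infty\}$, and with one arrow $u\to v$ for every arrow of $\Gamma$ from the colour of $u$ to the colour of $v$. Let $\indeg(v)$ be the number of arrows of $\Gamma(\gamma)$ ending at $v$. Take a variable $z_v$ for each vertex $v\ne\infty$, and set $z_\infty=0$. For a total order $w$ on the vertices of $\Gamma(\gamma)$ put
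\[\zeta_w=\prod_{\substack{\text{arrows }u\to v\\ v<_wu}}(z_u-z_v).\]
In $\Q[z_v:v\ne\infty]$, let $I$ be the ideal generated by all the $\zeta_w$, and let $I^\circ$ be the ideal generated by those $\zeta_w$ for which $w$ does not begin with $\infty$. The group $G_\gamma=\prod_{i\le n}\mathfrak S_{\gamma_i}$ permutes the vertices of each colour and preserves both ideals.

\begin{definition}\label{def:H}
Let $H_\gamma(\Gamma)=(I/I^\circ)^{\sgn}$ be the subspace on which $G_\gamma$ acts by the sign character. A homogeneous polynomial $f$ is given the weight
\[2\deg f+|\gamma|-\#\{\text{arrows of }\Gamma(\gamma)\},\]
and we set $L=\sum_{v\ne\infty}\bigl(z_v^2\partial_{z_v}-(\indeg(v)-1)z_v\bigr)$. If $\gamma\in\Z^n$ has a negative entry, we put $H_\gamma(\Gamma)=0$.
\end{definition}

The operator $L$ commutes with $G_\gamma$, and it preserves $I$ and $I^\circ$ by \eqref{eq:D}. So $H_\gamma(\Gamma)$ is an $L$-module, and all its weights have the same parity. Note that $H_0(\Gamma)=\Q$, in weight zero.

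\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[a)] If no arrow of $\Gamma$ starts at $\infty$, then $H_\gamma(\Gamma)=0$ for $\gamma\neq0$.
\item[b)] Adding a 2-cycle to $\Gamma$ does not change the $L$-module $H_\gamma(\Gamma)$, up to isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
In a), moving $\infty$ to the end of an order $w$ replaces $\zeta_w$ by one of its divisors. So $I=I^\circ$ when $\gamma\ne0$.

In b), let the 2-cycle join $i$ and $j$, and let $\Delta=\prod(z_u-z_v)$, the product over all $u$ of colour $i$ and $v$ of colour $j$. This polynomial is $G_\gamma$-invariant, and each $\zeta_w$ gets multiplied by $\pm\Delta$. So multiplication by $\Delta$ identifies the old space with the new one. It preserves weights, since the number of arrows grows by $2\deg\Delta$. It intertwines the operators, since by \eqref{eq:D} the sum $\sum\indeg(v)z_v$ grows by $D\Delta/\Delta$.
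\end{proof}

Suppose now that $\Gamma$ has no 2-cycles, and let $k\ne\infty$ be a vertex. The \emph{mutation} $\mu_k\Gamma$ is formed by adding an arrow $i\to j$ for each path $i\to k\to j$, reversing the arrows at $k$, and then cancelling 2-cycles. We have $\mu_k\mu_k\Gamma=\Gamma$. For $\gamma\in\N^n$ with $\gamma_k=0$, put
\begin{equation}\label{eq:ab}
a=\sum_i\gamma_i\,\#\{i\to k\},\qquad b=\sum_i\gamma_i\,\#\{k\to i\},
\end{equation}
where the sums include $i=\infty$. Mutation at $k$ interchanges $a$ and $b$. So for each such $\gamma$, the next theorem applies to at least one of $\Gamma$ and $\mu_k\Gamma$.

\begin{theorem}\label{thm:mut}
In this setting, write
\[H_r=H_{\gamma+r1_k}(\Gamma),\qquad H'_j=H_{\gamma+j1_k}(\mu_k\Gamma),\]
and assume that $\nu=a-b\ge0$. Then $H_r=0$ for $r>a$, and $H'_j=0$ for $j>b$. For every $r\geq0$ there is a filtration $H_r=F^0\supset\dots\supset F^{r+1}=0$ by $L$-submodules such that
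\[F^s/F^{s+1}\cong\Ext sV_\nu\otimes H'_{b-r+s}\qquad(0\le s\le r).\]
\end{theorem}

\begin{proof}
We use the notation of Section~\ref{sec:res}. Take $S$ to be the vertex set of $\Gamma(\gamma)$. For $v\in S$ of colour $i$, let $\alpha_v=\#\{i\to k\}$ and $\beta_v=\#\{k\to i\}$. Then $A$ and $B$ have the degrees \eqref{eq:ab}. In what follows, $w$ denotes an order on $S$, and both $\zeta_w$ and
\[\sigma=\sum_{v\in S}(\indeg(v)-1)z_v\]
are computed in $\Gamma(\gamma)$. For a $G_\gamma$-equivariant family of $R$-submodules $X_w$ of a fixed $K$-vector space, we abbreviate
\[[X_w]=\Bigl(\sum\nolimits_wX_w\Big/\sum\nolimits^\circ_wX_w\Bigr)^{\sgn},\]
where $\sum^\circ$ runs over the orders that do not begin with $\infty$. Taking sign components is exact, so we may do it first for the colour $k$ and afterwards for $G_\gamma$.

\smallskip\noindent\emph{Step 1: division by $A$.}
Let $x_1,\dots,x_r$ be the variables of colour $k$. An order on the vertices of $\Gamma(\gamma+r1_k)$ determines an order $w$ on $S$ and initial segments $T_1,\dots,T_r$ of $w$, where $T_i$ consists of the elements preceding the $i$th vertex of colour $k$. All such data occur. The corresponding generator of $I$ is
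\[\pm\zeta_w\,f_{T_1}(x_1)\cdots f_{T_r}(x_r).\]
The order begins with $\infty$ exactly when $w$ does and no $T_i$ is empty. Recall that $f_\emptyset=A$.

Identify $\Ext rR[x]$ with the polynomials over $R$ that are alternating in $x_1,\dots,x_r$, by $h_1\wedge\dots\wedge h_r\mapsto\det(h_i(x_{i'}))$. The alternating parts of $I$ and $I^\circ$ then become
\[\sum\nolimits_w\zeta_w\Ext rE_w\qquad\text{and}\qquad
\sum\nolimits^\circ_w\zeta_w\Ext rE_w+\sum\nolimits_w\zeta_w\,AR[x]\wedge\Ext{r-1}E_w,\]
the last sum being absent if $r=0$. Each vertex of colour $k$ receives $a$ arrows and sends $\beta_v$ arrows to $v$, so $L$ becomes $\nabla-\sigma$.

Put $U=R[x]_{<a}$ and $U_w=E_w\cap U$. Both are preserved by $\nabla$. Since $A$ is monic and lies in $E_w$, the decomposition $R[x]=U\oplus AR[x]$ restricts to $E_w=U_w\oplus AR[x]$. Thus a decomposition of $\Ext rR[x]$ that is independent of $w$ restricts to
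\[\Ext rE_w=\Ext rU_w\oplus\bigl(AR[x]\wedge\Ext{r-1}E_w\bigr).\]
The second summands make the same contribution to $I$ and to $I^\circ$. Hence
\begin{equation}\label{eq:H}
H_r\cong[\zeta_w\Ext rU_w],\qquad L=\nabla-\sigma.
\end{equation}
In particular $H_r=0$ for $r>a$.

\smallskip\noindent\emph{Step 2: duality.}
By Lemma~\ref{lem:basic}\,b), we may compute $H'_j$ without cancelling the 2-cycles in $\mu_k\Gamma$. Then $\alpha$ and $\beta$ are interchanged, and there are $\alpha_u\beta_v$ new arrows $u\to v$ for all $u,v\in S$. So $\zeta_w$ is replaced by $\pm\zeta_w\delta_w$, and $\sigma$ by $\sigma+az_\beta$. Step~1 used neither $a\ge b$ nor the absence of 2-cycles away from $k$, so it applies to this quiver. Identifying $R[x]_{<b}$ with $R[x]/(B)$, we get
\[H'_j\cong[\zeta_w\delta_w\Ext j\bar E'_w],\qquad L=\nabla'-az_\beta-\sigma .\]
This vanishes for $j>b$. The map $*$ commutes with $G_\gamma$, because $A$, $B$ and $\omega$ are invariant. By \eqref{eq:starlattice} and Lemma~\ref{lem:equiv}, it gives
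\begin{equation}\label{eq:H'}
H'_j\cong[\zeta_w\Ext{b-j}\bar E_w],\qquad L=\nabla-\sigma
\end{equation}
for $0\le j\le b$. This also holds for $j<0$, when both sides are zero.

\smallskip\noindent\emph{Step 3: division by $B$.}
Since $B$ is monic and lies in $E_w$, the decomposition $U=BR[x]_{<\nu}\oplus R[x]_{<b}$ restricts to
\[U_w=BR[x]_{<\nu}\oplus(E_w\cap R[x]_{<b})\cong(V_\nu\otimes_\Q R)\oplus\bar E_w.\]
The decomposition of $U$ is $R$-linear, $G_\gamma$-equivariant and independent of $w$. Taking exterior powers and using \eqref{eq:H} and \eqref{eq:H'}, we obtain isomorphisms of vector spaces
\begin{equation}\label{eq:sum}
H_r\cong\bigoplus_{s=0}^r\Ext sV_\nu\otimes[\zeta_w\Ext{r-s}\bar E_w]\cong\bigoplus_{s=0}^r\Ext sV_\nu\otimes H'_{b-r+s}.
\end{equation}
Let $F^s$ be the sum of the terms with index at least $s$. For $h\in V_\nu$, the formula for $DB$ gives
\[\nabla(Bh)=B\cdot\bigl(x^2\partial_x-(\nu-1)x\bigr)h=B\cdot Lh.\]
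So $\nabla$ preserves the submodule $BR[x]_{<\nu}$ of $U$. On the quotient $R[x]/(B)$ it induces the operator $\nabla$ used in \eqref{eq:H'}. By the Leibniz rule, $L$ preserves $F^s$ and acts on $F^s/F^{s+1}$ as $L\otimes1+1\otimes L$.

\smallskip\noindent\emph{Step 4: weights.}
Give $x$ and the $z_v$ degree one. Put $c=a+b-1$ and $\kappa=|\gamma|-\#\{\text{arrows of }\Gamma(\gamma)\}$. By Definition~\ref{def:H}, the weight is $2\deg+\kappa-rc$ on $H_r$. On $H'_j$, computed as in Step~2, it is $2\deg+\kappa-ab-jc$. The form on $W$ lowers degrees by $c$, so \eqref{eq:star} shows that $*$ is homogeneous of degree $\binom b2-jc$ on $\Ext jW$.

Let $h=h_1\wedge\dots\wedge h_s\in\Ext sV_\nu$ and $\eta\in H'_j$ be homogeneous, with $r=s+b-j$. Under \eqref{eq:sum}, $h\otimes\eta$ corresponds to $Bh_1\wedge\dots\wedge Bh_s\wedge*\eta$, whose weight is
\begin{multline*}
2\deg h+2sb+2\deg\eta+b(b-1)-2jc+\kappa-(s+b-j)c\\
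=\bigl(2\deg h-s(\nu-1)\bigr)+\bigl(2\deg\eta+\kappa-ab-jc\bigr).
\end{multline*}
This is the sum of the weights of $h$ and $\eta$.
\end{proof}

Call a framed quiver without 2-cycles \emph{reachable} if a sequence of mutations at vertices other than $\infty$ turns it into one in which no arrow starts at $\infty$.

\begin{corollary}[Hard Lefschetz]\label{cor:HL}
If $\Gamma$ is reachable, then every $H_\gamma(\Gamma)$ is Lefschetz, and only finitely many of them are nonzero.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:basic}\,a), it suffices to show that the conclusion holds for $\Gamma$ if and only if it holds for $\mu_k\Gamma$. Fix $\gamma$ with $\gamma_k=0$. After interchanging the two quivers if necessary, Theorem~\ref{thm:mut} applies.

If all the $H'_j$ are Lefschetz, so are all the $H_r$, by Lemma~\ref{lem:lef}. Conversely, suppose that all the $H_r$ are Lefschetz. We show by induction on $r\geq 0$ that $H'_{b-r}$ is Lefschetz. In the exact sequence
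\[0\to F^1\to H_r\to H'_{b-r}\to0,\]
the module $F^1$ is an iterated extension of the $\Ext sV_\nu\otimes H'_{b-(r-s)}$ with $1\le s\le r$. It is Lefschetz by the induction hypothesis and Lemma~\ref{lem:lef}. Hence so is $H'_{b-r}$, by part c) of that lemma.

Finally, each of the sequences $(H_r)$ and $(H'_j)$ has finitely many nonzero terms, and one is identically zero exactly when the other is. Letting $\gamma$ vary gives the finiteness statement.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Quantum seeds and their mutations}

We recall the definitions from \cite[Sections 3--4]{BZ}. Let $Q$ be a quiver without loops or 2-cycles on $\{1,\dots,n\}$, and fix $m\le n$. The vertices greater than $m$ are frozen. Put
\[\eps_{ij}=\#\{i\to j\}-\#\{j\to i\},\qquad\eps_j=(\eps_{ij})_{i\le n}\in\Z^n.\]
(The convention of \cite{DMSS} is obtained by reversing all arrows, which is immaterial for a statement about all quivers.)

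A \emph{quantum seed} $(Q,M)$ consists of such a quiver and a toric frame $M$. The latter is a map from $\Z^n$ to the ambient skew field. Its values are linearly independent over $\Z[q^{\pm1/2}]$ and satisfy
\[M(\nn)M(\nn')=q^{\Lambda(\nn,\nn')/2}M(\nn+\nn')\]
for an integral skew-symmetric form $\Lambda$. This form is required to be \emph{compatible} with $Q$:
\begin{equation}\label{eq:compat}
\Lambda(\eps_j,\nn)=\nn_j\qquad(j\le m,\ \nn\in\Z^n).
\end{equation}
Mutation at $k\le m$ is an involution on quantum seeds. It takes $(Q,M)$ to $(\mu_kQ,M')$, where $M'$ is the toric frame with $M'(1_i)=M(1_i)$ for $i\ne k$ and
\[M'(1_k)=M(-1_k+[-\eps_k]_+)+M(-1_k+[\eps_k]_+).\]
As $(Q,M)$ runs through a mutation class, the tuples $(M(1_1),\dots,M(1_n))$ are the \emph{quantum clusters}, and the elements $M(g)$ with $g\in\N^n$ are the \emph{quantum cluster monomials}.

The next lemma is the quantum binomial formula of~\cite{BZ}, written in our notation.

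\begin{lemma}\label{lem:binom}
If $\nn\in\Z^n$ has $\nn_k=\nu\geq0$, then
\[M'(\nn)=\sum_{s\ge0}\ch\bigl(\Ext sV_\nu\bigr)\,M\bigl(\nn-2\nu1_k+\nu[-\eps_k]_++s\eps_k\bigr).\]
\end{lemma}

\begin{proof}
Put $p=-1_k+[-\eps_k]_+$, so that $M'(1_k)=M(p)+M(p+\eps_k)$ and $\Lambda(p,\eps_k)=1$. In the expansion of $M'(1_k)^\nu$, choosing the second summand at a set $T\subset\{1,\dots,\nu\}$ of $s$ positions gives $q^{e/2}M(\nu p+s\eps_k)$, where $e=\sum_{i\in T}(2i-\nu-1)$. This $e$ is the weight of $\bigwedge_{i\in T}x^{i-1}\in\Ext sV_\nu$, which settles the case $\nn=\nu1_k$.

In general put $u=\nn-\nu1_k$. Then $M'(u)=M(u)$, and $\Lambda(u,\eps_k)=0$ by \eqref{eq:compat}. So $M(u)M'(1_k)=q^{\Lambda(u,p)}M'(1_k)M(u)$, and therefore
\[M'(\nn)=q^{-\nu\Lambda(u,p)/2}M(u)M'(1_k)^\nu.\]
It remains to note that $q^{-\nu\Lambda(u,p)/2}M(u)M(\nu p+s\eps_k)=M(u+\nu p+s\eps_k)$.
\end{proof}

\subsection{A formula for cluster monomials}

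For $g\in\Z^n$, let $Q^g$ be the framed quiver obtained from $Q$ by adding $[g_i]_+$ arrows $i\to\infty$ and $[-g_i]_+$ arrows $\infty\to i$, for each $i$. Thus $g$ is the additional column $\eps_\infty$. We have $\mu_k(Q^g)=(\mu_kQ)^{g'}$ for a unique $g'$, and we define the mutation of the triple $(Q,M,g)$ to be $(\mu_kQ,M',g')$. For $\gamma\in\N^m\subset\N^n$, write $\eps\gamma=\sum_{j\le m}\gamma_j\eps_j$.

\begin{theorem}\label{thm:formula}
Let $(Q^0,M^0)$ be a quantum seed, let $g^0\in\N^n$, and let $(Q,M,g)$ be obtained from $(Q^0,M^0,g^0)$ by a sequence of mutations. Then $Q^g$ is reachable, and
\begin{equation}\label{eq:formula}
M^0(g^0)=\sum_{\gamma\in\N^m}\ch H_\gamma(Q^g)\;M(g+\eps\gamma).
\end{equation}
\end{theorem}

\begin{proof}
Since $g^0\in\N^n$, no arrow of the initial framed quiver starts at $\infty$. So all the framed quivers in the sequence are reachable, and the sums are finite by Corollary~\ref{cor:HL}. For the empty sequence, \eqref{eq:formula} is Lemma~\ref{lem:basic}\,a). It remains to show that the right hand side is the same for $(Q,M,g)$ and for its mutation $(Q',M',g')$ at $k$.

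Fix $\gamma\in\N^m$ with $\gamma_k=0$. We show that the terms indexed by $\gamma+\N1_k$ have the same sum for the two triples. Interchanging the triples if necessary, we may assume that Theorem~\ref{thm:mut} applies to $\Gamma=Q^g$, and we use its notation. The $k$th entry of $g+\eps\gamma$ is $b-a=-\nu$. Mutation changes the sign of $\eps_{ij}$ if $k\in\{i,j\}$. Otherwise, including the case $j=\infty$,
\[\eps'_{ij}=\eps_{ij}+[\eps_{ik}]_+[\eps_{kj}]_+-[-\eps_{ik}]_+[-\eps_{kj}]_+ .\]
Multiplying by $\gamma_j$ and summing over $j$, with $\gamma_\infty=1$, gives
\begin{align*}
g'+\eps'\gamma&=g+\eps\gamma+2\nu1_k+b[\eps_k]_+-a[-\eps_k]_+\\
&=g+\eps\gamma+2\nu1_k-\nu[-\eps_k]_++b\,\eps_k.
\end{align*}
This vector has $k$th entry $\nu$, and $\eps'_k=-\eps_k$ has $k$th entry zero. So Lemma~\ref{lem:binom} yields
\[M'(g'+\eps'\gamma+j\eps'_k)=\sum_{s\ge0}\ch\bigl(\Ext sV_\nu\bigr)\,M\bigl(g+\eps\gamma+(b-j+s)\eps_k\bigr).\]
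Multiply by $\ch H'_j$ and sum over $0\le j\le b$, the other $H'_j$ being zero. On the right, $M(g+\eps\gamma+r\eps_k)$ acquires the coefficient
\[\sum_{s=0}^r\ch\bigl(\Ext sV_\nu\bigr)\ch H'_{b-r+s},\]
which equals $\ch H_r$ by Theorem~\ref{thm:mut}.
\end{proof}

\subsection{Positivity results}

\begin{theorem}[Lefschetz property]\label{thm:main}
Let $Y$ be a quantum cluster monomial in the quantum cluster algebra of any quiver without loops or 2-cycles and any compatible form. Let $(Z_1,\dots,Z_n)$ be any quantum cluster. Then $Y$ is a finite sum $\sum_\nn c_\nn(q)Z_1^{\nn_1}\cdots Z_n^{\nn_n}$, and each $c_\nn(q)$ is a sum of polynomials $P_{N,d}(q)$ with the same $N$ and the same parity of $d$. In particular $c_\nn(q)\in\N[q^{\pm1/2}]$.
\end{theorem}

\begin{proof}
Write $Y=M^0(g^0)$ and $Z_i=M(1_i)$, and apply Theorem~\ref{thm:formula} to a sequence of mutations leading from the first seed to the second. Let $\Lambda$ be the form of $M$. By \eqref{eq:compat} we have $\Lambda(\eps\gamma,1_j)=\gamma_j$ for $j\le m$, so distinct $\gamma$ give distinct exponents $\nn=g+\eps\gamma$. Also
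\[M(\nn)=q^{N/2}Z_1^{\nn_1}\cdots Z_n^{\nn_n},\qquad N=-\sum_{i<j}\Lambda(1_i,1_j)\,\nn_i\nn_j.\]
Hence each nonzero $c_\nn(q)$ equals $q^{N/2}\ch H_\gamma(Q^g)$ for a single $\gamma$. By Corollary~\ref{cor:HL} and Lemma~\ref{lem:lef}\,a), $H_\gamma(Q^g)$ is a direct sum of modules $V_{d+1}$, each of which contributes $P_{N,d}(q)$. The integers $d$ have the same parity, because the weights of $H_\gamma(Q^g)$ do.
\end{proof}

\begin{corollary}[Lee--Schiffler \cite{LS}]
In the commutative cluster algebra of any quiver without loops or 2-cycles, every cluster monomial is a Laurent polynomial with coefficients in $\N$ in every cluster.
\end{corollary}

\begin{proof}
Put $q^{1/2}=1$, and let $M(\nn)$ be the ordinary Laurent monomial in a cluster. Lemma~\ref{lem:binom} is then the binomial theorem, and needs no compatible form. The proof of Theorem~\ref{thm:formula} makes no other use of $\Lambda$. So \eqref{eq:formula} holds with $\dim$ in place of $\ch$.
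\end{proof}

\begin{example}
Let $Q$ be the Kronecker quiver $1\rightrightarrows2$, and let $g=(-2,1)$. Then $Q^g$ is the cycle $\infty\rightrightarrows1\rightrightarrows2\to\infty$. Mutating at $2,1,2$ in turn changes $g$ into $1_2$, so \eqref{eq:formula} expands a cluster variable. For $\gamma=(1,1)$, the six orders give
\[I=(z_1^2,\,z_2),\qquad I^\circ=\bigl(z_1^2,\,(z_1-z_2)^2\bigr).\]
Thus $H_\gamma(Q^g)$ has the basis $z_2,\ z_1z_2$, in weights $-1$ and $1$. The operator $L=z_1^2\partial_{z_1}+z_2^2\partial_{z_2}-z_1-z_2$ sends $z_2$ to $-z_1z_2$. The coefficient of $M(0,-1)$ in this cluster variable is therefore $q^{-1/2}+q^{1/2}$.
\end{example}

\end{document}
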